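\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\re{{\mathbb R}}
\def\Hc{{\mathbb H}^n_c}
\def\gE{g_{{}_{\mathbb E}}}
\def\A{{\mathcal A}}
\def\LL{{\mathcal L}}
\def\Y{{\bf Y}}
\def\s{{\bf s}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Sharp Yamabe constants of products with Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed Einstein manifold $(M^m,g)$ of positive scalar curvature and any $n\geq2$, we prove that the Yamabe minimizers of $M\times\re^n$ depend only on the Euclidean variable. This gives the exact limit of the Yamabe constants of the products $(M\times N,g+rh)$ as $r\to\infty$. We also show that the Yamabe constant of $S^m\times\Hc$, $0\leq c\leq1$, is smallest at $c=0$, which determines the surgery constants of Ammann, Dahl and Humbert in codimension at least four and in dimensions at most six. For general Yamabe metrics the symmetry fails, and we find the optimal loss. This answers a question of Akutagawa, Florit and Petean.
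\end{abstract}

\maketitle

\section{Introduction}

Let $(X^k,G)$ be a Riemannian manifold of dimension $k\geq3$ with scalar curvature $\s_G$. All manifolds are assumed connected. Put $a_k=\frac{4(k-1)}{k-2}$ and $p_k=\frac{2k}{k-2}$. The Yamabe constant of $[G]$ is
$$Y(X,[G])=\inf_{0\not\equiv f\in C_c^\infty(X)}Q_G(f),\qquad
Q_G(f)=\frac{\int_X(a_k|\nabla f|^2+\s_Gf^2)\,d\mu_G}{\|f\|_{p_k}^2}.$$
When $X$ is closed, $G$ is a {\it Yamabe metric} if the constants minimize $Q_G$, and the {\it Yamabe invariant} $Y(X)$ is the supremum of $Y(X,[G])$ over all $G$. We write $V_k$ for the volume of the unit sphere $S^k$, and $\Y_k=k(k-1)V_k^{2/k}$.

From now on $m,n\geq2$ and $k=m+n$. Let $(M^m,g)$ and $(N^n,h)$ be closed, with $\s_g>0$. Akutagawa, Florit and Petean \cite[Theorems 1.1 and 1.3]{AFP} proved that
\begin{equation}\label{limit}
\lim_{r\to\infty}Y(M\times N,[g+rh])=Y(M\times\re^n,[g+\gE])<\Y_k .
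\end{equation}
They bounded this number above by the infimum $Y_{\re^n}$ of $Q_{g+\gE}$ over functions of $\re^n$ alone. For constant $\s_g$ they found \cite[Theorem 1.4]{AFP}
\begin{equation}\label{restricted}
Y_{\re^n}(M\times\re^n,g+\gE)=\frac{C(m,n)}{\sigma_{m,n}}\,\s_g^{m/k}\Vol(M,g)^{2/k}.
\end{equation}
Here $C(m,n)=k\,a_k^{n/k}n^{-n/k}m^{-m/k}$, and $\sigma_{m,n}$ is the best constant in the Gagliardo--Nirenberg inequality on $\re^n$,
\begin{equation}\label{GN}
\|u\|_{p_k}^2\leq\sigma_{m,n}\|\nabla u\|_2^{2n/k}\|u\|_2^{2m/k}.
\end{equation}
They asked whether the limit \eqref{limit} equals \eqref{restricted} when $g$ is a Yamabe metric.

To our knowledge this has remained open even for $S^2\times\re^2$. Petean \cite{P} settled the analogous problem for $n=1$ and $g$ Einstein. For $n\geq2$, non-sharp lower bounds were obtained by Petean and Ruiz \cite{PR1,PR2} and by Ammann, Dahl and Humbert \cite{ADH2,ADH4}. Symmetrization reduces the Einstein case to the sphere; see \cite{PR1,Sung}. Petean and Ruiz \cite{PR3} checked numerically that the minimizer for $Y_{\re^n}$ is a stable critical point when $g$ is a Yamabe metric and $k\leq9$.

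Denote the value of \eqref{restricted} for the round sphere by
$$\Y_{m,n}:=\frac{C(m,n)\,\Y_m^{m/k}}{\sigma_{m,n}}.$$
Our first result computes the limit \eqref{limit} for every Einstein metric, in all dimensions.

\begin{Theorem}\label{main}
If $(M^m,g)$ is closed and $\Ric_g\geq(m-1)g$, then for every closed $(N^n,h)$,
$$\lim_{r\to\infty}Y(M\times N,[g+rh])=Y(M\times\re^n,[g+\gE])\geq\Big(\frac{\Vol(M,g)}{V_m}\Big)^{2/k}\Y_{m,n}.$$
If $\Ric_g=(m-1)g$, equality holds, that is,
$$Y(M\times\re^n,[g+\gE])=Y_{\re^n}(M\times\re^n,g+\gE),$$
and every minimizer in $W^{1,2}(M\times\re^n)$ is a function of $\re^n$ alone.
\end{Theorem}

Together with \eqref{limit}, this proves $\Y_{m,n}<\Y_{m+n}$ for all $m,n\geq2$, as predicted in \cite{AFP}.

Let $\Hc$ be the simply connected space form of curvature $-c^2$, so that ${\mathbb H}_0^n=\re^n$. We give $S^m\times\Hc$ the product metric.

\begin{Theorem}\label{hyp}
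For every $c\in[0,1]$,
$$Y(S^m\times\Hc)\geq Y(S^m\times\re^n)=\Y_{m,n}.$$
\end{Theorem}

Ammann, Dahl and Humbert \cite[Corollary 1.4]{ADH1} defined constants $\Lambda_{k,j}>0$, $j\leq k-3$, such that $Y(X')\geq\min\{Y(X),\Lambda_{k,j}\}$ whenever $X'$ is obtained from a closed $k$-manifold $X$ by surgery on a $j$-sphere.

\begin{Corollary}\label{surgery}
If $m\geq3$ or $m+n\leq6$, then $\Lambda_{m+n,n-1}=\Y_{m,n}$.
\end{Corollary}

The table compares these values with the earlier lower bounds collected in \cite{ADH4}. The decimals for $\Y_{m,n}$ come from the numerical computations in \cite{AFP}. No proof below uses them.
$$
\begin{array}{cc|cc|cc}
&&\multicolumn{2}{c|}{Y(S^m\times\re^n)/\Y_k}&\multicolumn{2}{c}{\Lambda_{k,n-1}}\\
m&n&\text{earlier bound}&\text{value}&\text{earlier bound}&\text{value}\\ \hline
2&2&0.68&0.965&38.9&59.405\\
2&3&0.63&0.954&45.1&75.397\\
3&2&0.75&0.990&56.6&78.186\\
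2&4&0.568&0.952&49.9&91.683\\
7&2&0.747&0.999&109.2&147.751
\end{array}
$$
For instance, $Y(S^2\times N)\geq\Y_{2,2}\approx59.40$ for every closed surface $N$, whereas $Y(\mathbb{CP}^2)=12\sqrt2\pi\approx53.31$. The same bound holds for all connected sums of copies of $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, since these arise from $S^4$ by surgeries on circles.

For general Yamabe metrics the answer to the question of \cite{AFP} is negative, and we can say exactly by how much.

\begin{Theorem}\label{counter}
Let $m\geq3$. For every Yamabe metric $g$ of positive scalar curvature on a closed manifold $M^m$,
$$Y(M\times\re^n,[g+\gE])\geq\Big(\frac{a_{m+n}}{a_m}\Big)^{\frac m{m+n}}Y_{\re^n}(M\times\re^n,g+\gE).$$
The constant, which is less than $1$, is the largest one valid for all such $(M,g)$. In particular, for all $m\geq3$ and $n\geq2$ there are Yamabe metrics with $Y<Y_{\re^n}$.
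\end{Theorem}

To prove Theorems \ref{main} and \ref{hyp} we complete a square in the $S^m$-derivatives. This leaves, on each slice $\{y\}\times\Hc$, a functional with two power nonlinearities. Its least energy satisfies two differential inequalities in the coefficients, and these allow a calibration argument on the sphere. The exponents and the completed square are familiar from the sharp inequalities of \cite{DD,CNV} and from the weighted Yamabe problem \cite{Case}. The variable $u^{-2/(k-2)}$ is that of Obata-type rigidity arguments, such as the one for cylinders in \cite{DEL}.

Section 2 introduces the functional on the slices and compares different values of $c$. Section 3 proves the differential inequalities. We prove Theorems \ref{main} and \ref{hyp} and Corollary \ref{surgery} in Section 4, and Theorem \ref{counter} in Section 5.

\section{Preliminaries}

For $c\in[0,1]$ put
\begin{gather*}
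p=\frac{2k}{k-2},\qquad q=\frac p2+1=\frac{2(k-1)}{k-2},\qquad\beta=\frac{m-1}{k-1},\\
\s_c=m(m-1)-c^2n(n-1),\qquad\lambda=\frac{\s_c}{2(k-1)}.
\end{gather*}
For $u\in W^{1,2}(\Hc)$, $\alpha>0$ and $\eta\in\re$, define
\begin{gather*}
E(u)=\frac{\int(a_k|\nabla u|^2+\s_cu^2)}{(k-1)(k-2)},\qquad I(u)=\int u_+^q,\qquad J(u)=\int u_+^p,\\
\A(u)=\A_{\alpha,\eta}(u)=E(u)+\frac{2m\eta}{k-1}I(u)-\alpha J(u).
\end{gather*}
The spectrum of $-\Delta$ on $\Hc$ starts at $c^2(n-1)^2/4$, and
\begin{equation}\label{disc}
c^2(n-1)^2+\frac{4\s_c}{a_k}=(m-1)^2+\beta(n-1)(1-c^2)\geq1 .
\end{equation}
Hence $\sqrt E$ is equivalent to the $W^{1,2}$-norm. The exponents $2<q<p$ are subcritical in dimension $n$, and $I^2\leq\|u\|_2^2J\leq CEJ$.

If $u_+\not\equiv0$, then $t\mapsto\A(tu)$ has exactly one positive critical point, a nondegenerate global maximum. It is determined by
\begin{equation}\label{nehari}
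(k-2)E+2m\eta\tau I=k\alpha\tau^2J,\qquad\tau=t^{2/(k-2)}.
\end{equation}
Substituting $z=\tau\sqrt{J/E}$ gives
\begin{equation}\label{max}
\max_{t>0}\A(tu)=E^{\frac k2}J^{1-\frac k2}\max_{z>0}z^{k-2}\Big(1+\frac{2m\eta I}{(k-1)\sqrt{EJ}}\,z-\alpha z^2\Big).
\end{equation}
The last maximum, and the point where it is attained, lie between positive constants independent of $u$, locally uniformly in $(\alpha,\eta)$. At a nonzero critical point of $\A$ we have $\tau=1$. Using also the Sobolev inequality, we get for such points
\begin{equation}\label{bounds}
C^{-1}\leq E(u)\leq C\A(u),\qquad I(u)\leq C\A(u).
\end{equation}
Define
$$F_c(\alpha,\eta)=\inf_{u_+\not\equiv0}\ \max_{t>0}\A_{\alpha,\eta}(tu).$$
By a {\it ground state} we mean a positive radial critical point $u=u(r)$ of $\A$, with $u'<0$ for $r>0$, whose Morse index among radial functions is one.

\begin{Lemma}\label{exist}
$F_c(\alpha,\eta)=\A(u)$ for some ground state $u$. The function $c\mapsto F_c(\alpha,\eta)$ is continuous on $(0,1]$ and lower semicontinuous at $0$.
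\end{Lemma}

\begin{proof}
By rearrangement we may take a minimizing sequence of nonnegative radial nonincreasing functions with $J=1$. It is bounded in $W^{1,2}$ by \eqref{max}. Since $u(r)^2\Vol(B_r)\leq\|u\|_2^2$, Rellich's theorem gives a subsequence converging in $L^p\cap L^q$. The limit is a minimizer.

Scale it so that $\tau=1$ in \eqref{nehari}. It is then a critical point which minimizes $\A$ on the hypersurface $\{\A'(u)u=0\}$, so it has index one. It is smooth and positive by elliptic regularity and the maximum principle. If $u'(r_0)=0$ with $r_0>0$, monotonicity gives $u''(r_0)=0$, and $u$ would be constant by ODE uniqueness.

For $c>0$, identify the spaces $\Hc$ by homotheties. A small change of $c$ changes $E,I,J$ by factors uniformly close to $1$, so \eqref{max} gives continuity. Finally, $\Hc$ satisfies the Euclidean isoperimetric inequality. For small $c$, Schwarz rearrangement onto $\re^n$ therefore preserves $I$ and $J$ and multiplies $E$ by at most $\s_0/\s_c$. This gives lower semicontinuity at $0$.
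\end{proof}

Let $u$ be a ground state. Write $A(r)=c^{-1}\sinh(cr)$, with $A=r$ if $c=0$, and $\kappa=A'/A$. Then $\kappa'=c^2-\kappa^2$. At infinity,
$$u''+(n-1)\kappa u'=(\s_c/a_k+o(1))u.$$
By the Poincar\'e--Perron theorem, $u'/u$ tends to a root of the limiting characteristic equation, and $u\in L^2$ selects the smaller root. By \eqref{disc},
\begin{equation}\label{decay}
u'/u\to-\gamma,\qquad2\gamma\geq c(n-1)+1.
\end{equation}
In terms of $v=u^{-2/(k-2)}$, the Euler--Lagrange equation and its derivative are
\begin{gather}
v\Delta v-\frac k2v'^2+\lambda v^2+m\eta v=\frac k2\alpha,\label{eq}\\
v(\Delta v)'=v'\,(kv''-\Delta v-2\lambda v-m\eta).\label{deq}
\end{gather}
Here $v'>0$ for $r>0$, and $v''(0)>0$ because $v$ is not constant. At infinity $v'/v$ has a positive limit, and $v''/v$ is bounded by \eqref{eq}. These facts and \eqref{decay} justify the integrations by parts below.

\begin{Lemma}\label{convex}
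If $0\leq c<1$, then $X:=v''-\kappa v'>0$ for $r>0$.
\end{Lemma}

\begin{proof}
Let $\Phi=\kappa v'-\eta-\big(c^2+\beta(1-c^2)\big)v$. From $(\kappa v')'=c^2v'+\kappa X$, $\Delta v=X+n\kappa v'$ and \eqref{deq} we obtain
$$\Phi'=\kappa X-\beta(1-c^2)v',\qquad(A^nv^{1-k}X)'=mA^nv^{-k}v'\,\Phi.$$
The function $A^nv^{1-k}X=O(A^nu^2)$ vanishes at $0$ and, by \eqref{decay}, at infinity. If it were not positive on $(0,\infty)$, it would have an interior minimum with $X\leq0$. There $\Phi=0$ and $\Phi'<0$, so its second derivative would be negative. This is impossible at a minimum.
\end{proof}

\begin{Proposition}\label{compare}
$F_c(\alpha,\eta)\geq F_0(\alpha,\eta)$ for all $c\in[0,1]$.
\end{Proposition}

\begin{proof}
Let $0<c<1$, and let $u$ be a ground state realizing $F_c$. Write $\A(u)=\int(K+G)$, where
$$K=v^{-k}v'^2=\frac{4u'^2}{(k-2)^2},\qquad G(u)=\frac{2\lambda}{k-2}u^2+\frac{2m\eta}{k-1}u^q-\alpha u^p.$$
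The Euler--Lagrange equation gives
\begin{equation}\label{energy}
(K-G)'=-2(n-1)\kappa K.
\end{equation}
Consequently the function
$$T=K-G-\frac{2(n-1)}{k-1}\Big(\kappa v^{1-k}v'+\frac{c^2}{k-2}v^{2-k}\Big)$$
satisfies $T'=-\frac{2(n-1)}{k-1}\kappa v^{1-k}X<0$. It tends to zero at infinity, so $T>0$.

Integrate $\dv(\kappa^{-1}T\partial_r)=T'/\kappa+(n-c^2\kappa^{-2})T$ over $\Hc$, and use $\int v^{1-k}X=(k-1)\int K-n\int\kappa v^{1-k}v'$. The result is
$$n\A(u)-2D=-c^2\int\kappa^{-2}T<0,\qquad D:=\int\Big(K-\frac{c^2n(n-1)u^2}{(k-1)(k-2)}\Big).$$
Multiplying the metric by $\ell^2$ turns $\Hc$ into ${\mathbb H}^n_{c/\ell}$, and $\A(u)$ into $\ell^{n-2}D+\ell^n(\A(u)-D)$. The maximum in $t$ is nondegenerate, so the derivative of $\max_t\A(tu)$ at $\ell=1$ is $n\A(u)-2D<0$. Hence $F_{c'}<F_c$ for $c'$ slightly less than $c$.

By Lemma \ref{exist}, $c\mapsto F_c$ attains its minimum on $[0,c_0]$ for each $c_0<1$. It can only do so at $0$. The case $c=1$ follows by continuity.
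\end{proof}

\section{Ground states on Euclidean space}

In this section $c=0$, so $\kappa=1/r$ and $2\lambda=m\beta$. We write $F=F_0$, and prove the following proposition through a series of lemmas.

\begin{Proposition}\label{key}
The function $F$ is $C^2$ on $(0,\infty)\times\re$, and
$$F_{\eta\eta}>0,\qquad F_{\eta\eta}-2\eta F_{\alpha\eta}+2mF_\alpha>0.$$
\end{Proposition}

Fix any ground state. Since $v$ is increasing we may use it as a variable, and a dot will denote $d/dv$. Put
$$P=\frac{(\Delta v)'}{v'},\qquad Z=\frac X{rv'}.$$
These are smooth even functions of $r$. Moreover $P$ is bounded by \eqref{deq}, $Z>0$ for $r>0$, and $Z\to0$ at infinity.

\begin{Lemma}\label{P}
$P$ is nonincreasing, and $\frac{m\beta}{k-2}<P<\frac{mn}{k-1}$.
\end{Lemma}

\begin{proof}
Since $nv''=\Delta v+(n-1)X$, equation \eqref{deq} reads
\begin{equation}\label{vP}
vP=\frac mn\Delta v+\frac{k(n-1)}nX-m\beta v-m\eta.
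\end{equation}
Also $(\Delta v)'=X'+nX/r$, that is, $\dot X=P-nZ$. Differentiating \eqref{vP} and $X=rv'Z$ gives
\begin{align}
R:=v\dot P&=(k-2)P-k(n-1)Z-m\beta,\label{R}\\
rZ'&=P-(n+2+r^2Z)Z.\label{Z}
\end{align}
Integrate \eqref{R} from infinity:
\begin{equation}\label{average}
P(v)=v^{k-2}\int_v^\infty\big(k(n-1)Z(s)+m\beta\big)s^{1-k}\,ds.
\end{equation}
This proves the lower bound for $P$. It also shows that $R(r)\leq0$ whenever $Z(r)=\max_{[r,\infty)}Z$. At any zero of $Z'$, including $r=0$, equations \eqref{R} and \eqref{Z} give
\begin{equation}\label{crit}
R=(3m+n-4)Z+(k-2)r^2Z^2-m\beta.
\end{equation}

Suppose that $Z'(r_0)>0$, and let $r_1\in[0,r_0)$ be the last zero of $Z'$ before $r_0$. By \eqref{Z},
$$rZ''+(n+3+2r^2Z)Z'=\frac{v'}vR-2rZ^2.$$
If $R(r_1)<0$, then $Z''<0$ just to the right of $r_1$, which contradicts $Z'>0$ there. So $R(r_1)\geq0$. Let $r_2>r_0$ maximize $Z$ on $[r_0,\infty)$. Then $Z(r_2)>Z(r_1)\geq0$, and \eqref{crit} gives $R(r_2)>R(r_1)\geq0$. This contradicts \eqref{average}.

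Thus $Z$ is nonincreasing, and therefore $R\leq0$ everywhere. At $r=0$, \eqref{Z} and \eqref{crit} give
$$P(0)=(n+2)Z(0)\leq\frac{(n+2)m\beta}{3m+n-4}<\frac{mn}{k-1},$$
because $n(3m+n-4)-(n+2)(m-1)=(n-1)(2m+n-2)>0$.
\end{proof}

By \eqref{eq},
\begin{equation}\label{W}
W:=\Delta v+m\beta v+m\eta=\frac{m\beta}2v+\frac{k(v'^2+\alpha)}{2v}>\frac{m\beta}2v.
\end{equation}

\begin{Lemma}\label{Xi}
The function $\Xi=(mv+k\eta)/W$ is strictly increasing.
\end{Lemma}

\begin{proof}
We show that $\Theta=W^2\dot\Xi=mW-(mv+k\eta)\dot W$ is positive. By Lemma \ref{P}, $\dot W=P+m\beta$ is positive and nonincreasing. So $\Theta>0$ where $mv+k\eta\leq0$, and $\dot\Theta=-(mv+k\eta)\ddot W\geq0$ elsewhere. It remains to check $r=0$.

Write $P(0)=\frac{mt}{k-1}$. By Lemma \ref{P}, $\frac1n\leq\frac{m-1}{k-2}<t<n$. At $r=0$ we have $X=0$, and \eqref{vP} gives
$$\dot W=\frac{m(m-1+t)}{k-1},\qquad mv+k\eta=W+\frac{n(1-t)}{k-1}v.$$
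With \eqref{W} we obtain
$$\Theta(0)>\frac{mv(0)}{(k-1)^2}\Big[\frac{m(m-1)}2(n-t)-n(1-t)(m-1+t)\Big].$$
The bracket is positive if $t\geq1$. If $\frac1n<t<1$, it is nonnegative because $m\geq2$ and
$$n(1-t)(m-1+t)\leq(m-1)n(1-t^2)\leq(m-1)(n-t).\qedhere$$
\end{proof}

Let $d\rho=v^{-k}dx$. Then $J=\int d\rho$, $I=\int v\,d\rho$ and $L:=\int u^2dx=\int v^2d\rho$. Let $\mathcal H$ be the space of radial functions $f$ with $\int(f'^2+f^2)\,d\rho<\infty$. Since $v'/v$ is bounded, $f\mapsto v^{-k/2}f$ is an isomorphism from $\mathcal H$ onto the radial part of $W^{1,2}(\re^n)$.

The linearization of the left side of \eqref{eq} is $v\LL$, where
$$\LL f=\Delta f-k\frac{v'}vf'+\frac Wvf.$$
The potential $W/v$ lies between positive constants. The operator $\LL$ is symmetric for $d\rho$. Under the isomorphism above, the Hessian of $\A$ is a positive multiple of the quadratic form of $-\LL$.

The functions $1$, $v$ and $\zeta=rv'-v$ belong to $\mathcal H$. By \eqref{deq} and \eqref{W},
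\begin{equation}\label{three}
\LL1=\frac Wv,\qquad\LL v=\frac{k\alpha}v-m\eta,\qquad\LL\zeta=-m(\beta v+\eta).
\end{equation}
Integration by parts gives
\begin{equation}\label{zeta}
\int\zeta\,d\rho=-\beta I,\qquad\int\frac\zeta v\,d\rho=-\frac mkJ.
\end{equation}
The equality $\int\zeta\LL v\,d\rho=\int v\LL\zeta\,d\rho$ is then the Pohozaev identity
\begin{equation}\label{poho}
\alpha J=\beta L+(1+\beta)\eta I.
\end{equation}

\begin{Lemma}\label{moment}
$\beta I+\eta J>0$.
\end{Lemma}

\begin{proof}
It suffices to prove $LJ\leq(1+\beta)I^2$, for then \eqref{poho} gives
$$0<\alpha J^2\leq(1+\beta)I(\beta I+\eta J).$$
This is a reverse H\"older inequality of Berwald--Borell type (cf.\ \cite{Borell}), and we use the usual sign-change argument.

For $\ell=a+br^2$ with $a,b>0$, and $j>n/2$,
$$\int_{\re^n}\ell^{-j}=a^{-j}\Big(\frac{\pi a}b\Big)^{n/2}\frac{\Gamma(j-n/2)}{\Gamma(j)}.$$
So we can choose $a,b$ with $\int\ell^{-k}=J$ and $\int\ell^{1-k}=I$. Then $\delta(t)=\Vol\{v<t\}-\Vol\{\ell<t\}$ satisfies
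$$\int_0^\infty\delta\,t^{-k-1}dt=\int_0^\infty\delta\,t^{-k}dt=0.$$
By Lemma \ref{convex}, $v$ is a convex function of $r^2$, so $\{r:v(r)<\ell(r)\}$ is an interval. It is bounded because $v$ grows exponentially. Hence $\{\delta>0\}$ is a bounded interval $(t_1,t_2)$, which is nonempty since $\delta\not\equiv0$. It follows that
$$L-\int\ell^{2-k}=(k-2)\int_0^\infty\delta(t)(t-t_1)(t-t_2)t^{-k-1}dt\leq0.$$
As $k-2\geq n$, we conclude that
$$\frac{LJ}{I^2}\leq1+\frac{n/2}{(k-1)(k-2-n/2)}\leq1+\frac1{k-1}\leq1+\beta.\qedhere$$
\end{proof}

\begin{Lemma}\label{linear}
$\LL$ has trivial kernel in $\mathcal H$. If $\chi\in\mathcal H$ solves $\LL\chi=m+k\eta/v$, then $\int\chi\,d\rho>J$.
\end{Lemma}

\begin{proof}
Let $d\nu=(W/v)\,d\rho$, and define
$$\Cov(f_1,f_2)=\frac1{2\nu(\re^n)}\iint\big(f_1(x)-f_1(y)\big)\big(f_2(x)-f_2(y)\big)\,d\nu(x)\,d\nu(y).$$
The form of $-\LL$ has index one and is negative on constants. It is therefore nonnegative on $\{\int f\,d\nu=0\}$, which means that
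$$B(f):=\int f'^2d\rho-\Cov(f,f)\geq0\qquad(f\in\mathcal H).$$
Put $\tilde f(r)=\int_0^r|f'|$. Applying the last inequality to truncations shows that $\tilde f\in\mathcal H$. We have $|\tilde f(x)-\tilde f(y)|\geq|f(x)-f(y)|$. Hence $B(\tilde f)\leq B(f)$, with strict inequality unless $f$ is monotone.

We will also use Chebyshev's integral inequality. For nondecreasing nonconstant $f\in\mathcal H$, it gives
\begin{equation}\label{cheb}
\int f(\beta v+\eta)\,d\rho>\frac{\beta I+\eta J}J\int f\,d\rho.
\end{equation}

Suppose $\LL\varphi=0$ with $0\neq\varphi\in\mathcal H$. Pairing with the functions in \eqref{three} gives
$$\int\varphi\,d\nu=0,\qquad k\alpha\int\frac\varphi v\,d\rho=m\eta\int\varphi\,d\rho,\qquad\int\varphi(\beta v+\eta)\,d\rho=0.$$
By the first identity, $\varphi$ is nonconstant and $B(\varphi)=0$. So $\varphi$ is monotone, and we may assume that it is nondecreasing. Lemma \ref{Xi} and the first two identities give
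$$0<\Cov(\varphi,\Xi)=\int\varphi\Big(m+\frac{k\eta}v\Big)d\rho=m\Big(1+\frac{\eta^2}\alpha\Big)\int\varphi\,d\rho.$$
Now \eqref{cheb} and Lemma \ref{moment} contradict the third identity.

Next let $\LL\chi=m+k\eta/v=(W/v)\Xi$. Pairing with $1$ gives $\int(\chi-\Xi)\,d\nu=0$. Thus $\chi$ is a critical point, and so a minimizer, of the convex functional
$$f\mapsto B(f)+2\Cov(f,\Xi).$$
Replacing $\chi$ by $-\tilde\chi$ does not increase the first term. By Lemma \ref{Xi}, it strictly decreases the second unless $\chi$ is nonincreasing. So $\chi$ is nonincreasing, and it is nonconstant because $\Xi$ is.

Pairing the equation with $\zeta$, and using \eqref{three} and \eqref{zeta}, gives
$$\int(1-\chi)(\beta v+\eta)\,d\rho=0.$$
By \eqref{cheb} and Lemma \ref{moment}, $\int(1-\chi)\,d\rho<0$.
\end{proof}

The next lemma uses a continuation argument of the kind found in \cite{FL}.

\begin{Lemma}\label{unique}
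For each $(\alpha,\eta)$ the ground state is unique. It is a $C^1$ function of $(\alpha,\eta)$ with values in $W^{1,2}(\re^n)$.
\end{Lemma}

\begin{proof}
Every nonzero radial critical point $u$ is positive, by testing with $u_-$ and the maximum principle. It is also decreasing. Indeed, $K-G>0$ by \eqref{energy}, so $G(u)<0$ wherever $u'=0$. Since $G(u)/u^2$ is a concave quadratic polynomial in $u^{q-2}$ which is positive at $0$, this forces $G'(u)<0$, and so $u''<0$. Thus every critical point of $u(r)$ is a strict maximum, and $u'<0$ for $r>0$.

At a ground state, the radial Hessian of $\A$ is a compact perturbation of $2E$, and it is invertible by Lemma \ref{linear}. The implicit function theorem gives a locally unique $C^1$ family of radial critical points. The index is locally constant along this family, so it consists of ground states.

Fix $\alpha$ and continue a ground state in $\eta$. Along the branch, $|d\A/d\eta|=\frac{2m}{k-1}I\leq C\A$ by \eqref{bounds}. So on bounded intervals of $\eta$ the branch is bounded in $W^{1,2}$ and bounded away from zero. Radial functions embed compactly in $L^p\cap L^q$. By the equation, a subsequence therefore converges strongly at any finite endpoint to a nonzero critical point. The limit has index at most one by semicontinuity, and at least one by \eqref{nehari}. It is a ground state, so the branch continues.

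Every branch thus reaches $\eta=0$, and distinct branches cannot meet. At $\eta=0$ the equation rescales to $\Delta u-u+u^{p-1}=0$. By Kwong's theorem \cite{Kwong}, this has only one positive radial solution vanishing at infinity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{exist} and \ref{unique}, $F$ is the value of $\A$ on a $C^1$ family of critical points. Hence
$$F_\alpha=-J,\qquad F_\eta=\frac{2m}{k-1}I,$$
and $F$ is $C^2$. Let $\chi=-(\partial_\eta-2\eta\partial_\alpha)v\in\mathcal H$. Differentiating \eqref{eq} gives $\LL\chi=m+k\eta/v$. Since $I=\int v^{1-k}dx$, Lemma \ref{linear} yields
$$F_{\eta\eta}-2\eta F_{\alpha\eta}=2m\int\chi\,d\rho>2mJ=-2mF_\alpha.$$
This is the second inequality.

Replacing $v$ by $tv$ shows that $F(t^2\alpha,t\eta)=t^{2-k}F(\alpha,\eta)$. Therefore $2\alpha F_{\alpha\eta}+\eta F_{\eta\eta}=-2mI$. Eliminating $F_{\alpha\eta}$, we get
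$$(\alpha+\eta^2)F_{\eta\eta}>2m(\alpha J-\eta I).$$
The right side is clearly positive if $\eta\leq0$. If $\eta>0$, it equals $2m\beta(L+\eta I)>0$ by \eqref{poho}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{hyp}}

Let $\theta\in[0,\pi]$ be the distance from a pole of $S^m$. A function is {\it zonal} if it depends on the point of $S^m$ only through $\theta$. We first use Proposition \ref{key} in a calibration argument of the classical Weierstrass type.

\begin{Lemma}\label{calib}
Let $\xi=b(\theta)\sin\theta\,\partial_\theta$ with $b\in C^1[0,\pi]$. Then
$$\int_{S^m}F\Big(1+|\xi|^2,\frac{\dv\xi}m\Big)\geq V_mF(1,0),$$
with equality only if $\xi=0$.
\end{Lemma}

\begin{proof}
For $(\theta,s)\in[0,\pi]\times\re$ put
$$H=F\sin^{m-1}\theta,\qquad\hat H=\frac1mF_\eta\sin^m\theta,\qquad\Psi(\theta,s)=\int_0^s\hat H(\theta,s')\,ds',$$
where $F$ and its derivatives are evaluated at $(\alpha,\eta)=(1+s^2\sin^2\theta,\,s\cos\theta)$. Differentiation gives
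$$\partial_s(H-\Psi_\theta)=H_s-\hat H_\theta=\frac sm\sin^{m+1}\theta\,\big(F_{\eta\eta}-2\eta F_{\alpha\eta}+2mF_\alpha\big).$$
For $0<\theta<\pi$ this has the sign of $s$. So $H-\Psi_\theta\geq F(1,0)\sin^{m-1}\theta$, with equality only at $s=0$.

Now $\frac1m\dv\xi=b\cos\theta+\frac1mb'\sin\theta$, and $F$ is convex in $\eta$. Hence
\begin{align*}
F\Big(1+|\xi|^2,\frac{\dv\xi}m\Big)\sin^{m-1}\theta&\geq H(\theta,b)+\hat H(\theta,b)\,b'\\
&\geq F(1,0)\sin^{m-1}\theta+\frac d{d\theta}\Psi(\theta,b(\theta)).
\end{align*}
Since $\Psi$ vanishes for $\theta=0$ and $\theta=\pi$, integration proves the lemma.
\end{proof}

\begin{Lemma}\label{zonal}
Let $c\in[0,1]$, and let $f\in W^{1,2}(S^m\times\Hc)$ be smooth, positive and zonal. Suppose that the values $E,I,J$ on the slices $f(y,\cdot)$ are smooth functions of $y\in S^m$. Then $Q(f)\geq\Y_{m,n}$, and equality implies that $f$ is independent of $y$.
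\end{Lemma}

\begin{proof}
Define
$$\mathcal S(f)=\frac{\int(a_k|\nabla f|^2+\s_cf^2)}{(k-1)(k-2)}-\int f^p,$$
with integrals over $S^m\times\Hc$. Then $\max_{t>0}\mathcal S(tf)=C_kQ(f)^{k/2}$, where $C_k>0$ depends only on $k$. Taking the infimum over functions of $\re^n$ alone gives
\begin{equation}\label{level}
V_mF(1,0)=C_k\Y_{m,n}^{k/2}.
\end{equation}

For a smooth vector field $\xi$ on $S^m$, put $\alpha(y)=1+|\xi|^2$ and $\eta(y)=\frac1m\dv\xi$. We have $\frac4{k-2}f^{p/2}\nabla_yf=\frac2{k-1}\nabla_yf^q$. Expanding the square below and integrating by parts on $S^m$ therefore gives
\begin{equation}\label{square}
\mathcal S(f)=\int_{S^m}\A_{\alpha(y),\eta(y)}\big(f(y,\cdot)\big)\,dy+\int\Big|\frac2{k-2}\nabla_yf+f^{p/2}\xi\Big|^2.
\end{equation}

We now choose $\xi$ so that a single value of $t$ maximizes $\A_{\alpha(y),\eta(y)}(tf(y,\cdot))$ for every $y$. Let $\omega=2I/(kJ)$, and consider on $S^m$ the eigenvalue problem
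$$-\omega\dv(\omega\nabla w)+\frac{(k-2)E}{kJ}\,w=\tau^2w.$$
The operator is self-adjoint for $\omega^{-1}dy$ and has a positive potential. Its first eigenvalue is positive, and we call it $\tau^2$, with $\tau>0$. The first eigenfunction $w$ is positive, and it is zonal because the eigenvalue is simple.

The field $\xi=-\omega\nabla w/(\tau w)$ has the form required in Lemma \ref{calib}, and it satisfies
$$\frac{(k-2)E}{kJ}+\tau\omega\dv\xi=\tau^2(1+|\xi|^2).$$
This is \eqref{nehari} on every slice. So, with $t=\tau^{(k-2)/2}$, Proposition \ref{compare} gives
$$\A_{\alpha(y),\eta(y)}\big(tf(y,\cdot)\big)\geq F_c(\alpha(y),\eta(y))\geq F(\alpha(y),\eta(y)).$$
Apply \eqref{square} to $tf$, and then use Lemma \ref{calib} and \eqref{level}:
$$C_kQ(f)^{k/2}\geq\mathcal S(tf)\geq\int_{S^m}F(\alpha(y),\eta(y))\,dy\geq C_k\Y_{m,n}^{k/2}.$$
If equality holds, then $\xi=0$ and the square in \eqref{square} vanishes. Hence $\nabla_yf=0$.
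\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{hyp}]
Suppose either that $c=0$ and $\Ric_g\geq(m-1)g$, or that $M=S^m$ and $c\in[0,1]$. Given $0\neq f\in W^{1,2}(M\times\Hc)$, let $f^*(\cdot,x)$ be the zonal nonincreasing function on $S^m$ which is equimeasurable with $|f(\cdot,x)|$ for the normalized volume measures.

For these measures, rearrangement preserves all $L^s$-norms. It does not increase the $L^2$-norm of the gradient along $M$, by the P\'olya--Szeg\H o inequality that follows from the L\'evy--Gromov inequality \cite{BM}. It is a contraction in $L^2$, so by difference quotients it does not increase the $L^2$-norm of the gradient along $\Hc$ either. Since $\s_g\geq m(m-1)$, we obtain the known comparison (cf.\ \cite{PR1,Sung})
\begin{equation}\label{symm}
Q(f)\geq\Big(\frac{\Vol(M,g)}{V_m}\Big)^{2/k}Q(f^*).
\end{equation}

Fix a smooth positive $U\in W^{1,2}(\Hc)$. The function $f^*$ is a $W^{1,2}$-limit of functions $f_0+\varepsilon U$, with $\varepsilon>0$ and $f_0\geq0$ smooth, zonal and compactly supported. Lemma \ref{zonal} applies to these, so $Q(f^*)\geq\Y_{m,n}$. This proves the lower bounds in both theorems. For Einstein $g$ the opposite inequality follows from \eqref{restricted}, and the statement about the limit follows from \eqref{limit}.

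Finally, let $g$ be Einstein and let $f$ be a minimizer on $M\times\re^n$. Then $|f|$ is also a minimizer, so $f$ is smooth and has a strict sign. By \eqref{symm}, $f^*$ is a minimizer on $S^m\times\re^n$. It is therefore a finite-energy solution of the Yamabe equation, and is smooth, positive and bounded by local regularity theory. The Harnack and Schauder estimates give $|\nabla^jf^*(y,x)|\leq C_jf^*(y',x)$ for all $j,y,y',x$. Thus $E,I,J$ are smooth in $y$, and Lemma \ref{zonal} applies to $f^*$ itself. It follows that $f^*$, and hence $f$, depends only on $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surgery}]
If $m\geq3$ or $k\leq6$, then
$$\Lambda_{k,n-1}\geq\inf_{c\in[0,1]}Y(S^m\times\Hc)$$
by \cite{ADH3} and \cite[\S\S2.2--2.3]{ADH4}. The right side is $\Y_{m,n}$ by Theorem \ref{hyp}.

By its definition \cite[\S2.1]{ADH4}, $\Lambda_{k,n-1}\leq\mu$ whenever $-a_k\Delta u+\s_0u=\mu u^{p-1}$ has a positive solution $u\in L^2\cap L^\infty$ on $S^m\times\re^n$ with $\|u\|_p=1$. The minimizer for $Y_{\re^n}$ is such a solution, with $\mu=\Y_{m,n}$.
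\end{proof}

\section{General Yamabe metrics}

In this section $m\geq3$ and $\vartheta=(a_k/a_m)^{m/k}$. The inequality in Theorem \ref{counter} comes from the iterated H\"older argument of \cite{ADH2}, combined with \eqref{GN}. To show that it is sharp we use a scalar-flat manifold with many ends. The ends act on test functions like a potential, as in the ``crushed ice'' problem \cite{RT}.

\begin{Lemma}\label{ends}
For every $\delta>0$ there are points $x_1,\dots,x_j\in S^m$ and a scalar-flat metric $\hat g$ on $\Sigma=S^m\setminus\{x_1,\dots,x_j\}$, conformal to the round metric, such that
$$Y(\Sigma\times\re^n,[\hat g+\gE])<(1+\delta)\vartheta\,\Y_{m,n}.$$
Each end has coordinates in which $\partial^l(\hat g-\gE)=O(|x|^{2-m-l})$ for all $l\geq0$.
\end{Lemma}

\begin{proof}
Let $\mathsf G_x$ be the Green's function of $-\Delta+\frac{m(m-2)}4$ on $S^m$ with pole $x$, normalized to have mean value $1$. Put $w=\frac1j\sum_i\mathsf G_{x_i}$ and $\hat g=w^{4/(m-2)}g_{S^m}$. This metric is scalar-flat, and stereographic projection from each $x_i$ gives the stated coordinates. Let the points become equidistributed as $j\to\infty$. Since $x\mapsto\mathsf G_x$ is continuous into $L^1$, we have $w\to1$ in $L^1(S^m)$.

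For $0<\varepsilon<1$, the function $\phi=(w^{-1}-\varepsilon)_+$ is Lipschitz and compactly supported in $\Sigma$. Testing the equation for $w$ with $\phi$ gives
$$\int_\Sigma|\nabla\phi|_{\hat g}^2\,d\mu_{\hat g}=\int_{\{w<1/\varepsilon\}}\frac{|\nabla w|^2}{w^2}=\frac{m(m-2)}4\int_{S^m}w\phi\leq\frac{m(m-1)}{a_m}V_m.$$
By bounded convergence, $\int\phi^s\,d\mu_{\hat g}\to(1-\varepsilon)^sV_m$ for $s=2$ and $s=p$. By the scaling computation behind \eqref{restricted},
$$\inf_{U\in C_c^\infty(\re^n)}Q_{\hat g+\gE}(\phi U)=\frac{C(m,n)}{\sigma_{m,n}}\Big(\frac{a_k\|\nabla\phi\|_2^2}{\|\phi\|_2^2}\Big)^{m/k}\frac{\|\phi\|_2^2}{\|\phi\|_p^2}.$$
As $j\to\infty$ and then $\varepsilon\to0$, the upper limit of the right side is at most $\vartheta\Y_{m,n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
First we prove the inequality. For $f\in C_c^\infty(M\times\re^n)$ put
$$\psi(y)=\|f(y,\cdot)\|_2,\qquad D_1=\int|\nabla_xf|^2,\qquad D_2=\int\big(a_k|\nabla_yf|^2+\s_gf^2\big).$$
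Apply \eqref{GN} on each slice, and then H\"older's inequality on $M$ with exponents $\frac{k-2}n$ and $\frac{k-2}{m-2}$. This gives
$$\|f\|_p^2\leq\sigma_{m,n}D_1^{n/k}\|\psi\|_{p_m}^{2m/k}.$$
Since $|\nabla\psi|^2\leq\int|\nabla_yf|^2dx$ and $a_k<a_m$, we have $Y(M,[g])\|\psi\|_{p_m}^2\leq\frac{a_m}{a_k}D_2$. Also $a_kD_1+D_2\geq C(m,n)D_1^{n/k}D_2^{m/k}$. Therefore
$$Q(f)\geq\vartheta\,\frac{C(m,n)}{\sigma_{m,n}}\,Y(M,[g])^{m/k}.$$
For a Yamabe metric the right side is $\vartheta Y_{\re^n}$, by \eqref{restricted}.

Second, we construct the examples. Fix a small $\delta>0$, and take $(\Sigma,\hat g)$ from Lemma \ref{ends}. Choose a closed $(M_0^m,g_0)$ with
$$(1-\delta)\Y_m<Y(M_0,[g_0])<\Y_m,$$
for instance $S^{m-1}\times S^1$ with a long circle (Kobayashi and Schoen; see \cite[\S3]{AFP}). Because $Y(M_0,[g_0])<\Y_m$, the set $\mathcal K$ of positive Yamabe minimizers of unit $L^{p_m}$-norm is compact in $C^2$. So we can choose distinct points $z_1,\dots,z_j\in M_0$ so close together that
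\begin{equation}\label{close}
\max_i\psi(z_i)\leq(1+\delta)\min_i\psi(z_i)\qquad\text{for all }\psi\in\mathcal K.
\end{equation}

In the coordinates $y=\varepsilon^3x$ on an end of $\Sigma$, the metric $\varepsilon^6\hat g$ is $\gE+O((\varepsilon^3/|y|)^{m-2})$. Cut the $i$-th end at $|y|=2\varepsilon$ and remove $B_\varepsilon(z_i)$ from $M_0$. Identify the annuli $\varepsilon\leq|y|\leq2\varepsilon$ using normal coordinates at $z_i$, and interpolate between the two metrics with a cutoff function of $|y|/\varepsilon$. Doing this for all $i$ gives a closed manifold $(M,g_\varepsilon)$. On the annuli, the derivatives of order $l\leq2$ of $g_\varepsilon-\gE$ are $O(\varepsilon^{2-l})$. Hence $\s_{g_\varepsilon}$ is bounded uniformly in $\varepsilon$.

For small $t>2\varepsilon$, let $\Omega_t\subset M$ be the complement of $M_0\setminus\bigcup_iB_t(z_i)$. It has volume $O(t^m)$, and on it $g_\varepsilon$ is $(1+O(t^2))$-bi-Lipschitz to $\varepsilon^6\hat g$. The latter metric is scalar-flat and conformal to a domain in $S^m$, so
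\begin{equation}\label{localsob}
\Y_m\|f\|_{p_m}^2\leq(1+Ct^2)\,a_m\|\nabla f\|_2^2\qquad(f\in C_c^\infty(\Omega_t)).
\end{equation}
By a partition of unity, for each $Y'<\Y_m$ there is a constant $C'$, independent of small $\varepsilon$, such that
\begin{equation}\label{globalsob}
Y'\|f\|_{p_m}^2\leq a_m\|\nabla f\|_2^2+C'\|f\|_2^2\qquad\text{on }(M,g_\varepsilon).
\end{equation}

Third, we locate the Yamabe metrics of $[g_\varepsilon]$. Let $\psi_\varepsilon$ be a positive Yamabe minimizer for $g_\varepsilon$ of unit $L^{p_m}$-norm, and put $Y_\varepsilon=Y(M,[g_\varepsilon])$. These numbers are bounded below, and $\limsup Y_\varepsilon\leq Y(M_0,[g_0])<\Y_m$ because points have zero capacity.

We can thus apply the Trudinger--Aubin argument (cf.\ \cite[\S4]{LP}). Testing the Yamabe equation with a power of $\psi_\varepsilon$ slightly above $1$, and using \eqref{globalsob} with $Y'>Y(M_0,[g_0])$, bounds $\psi_\varepsilon$ in $L^s$ for some $s>p_m$. Moser iteration with \eqref{globalsob} then bounds $\psi_\varepsilon$, and hence $\Delta\psi_\varepsilon$, uniformly in $L^\infty$.

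Along a subsequence, $Y_\varepsilon$ converges and $\psi_\varepsilon\to\psi$ in $C^2_{\rm loc}(M_0\setminus\{z_1,\dots,z_j\})$. The limit is bounded and has unit $L^{p_m}$-norm. Its singularities are removable, and it solves the Yamabe equation on $M_0$ with constant $\lim Y_\varepsilon\leq Y(M_0,[g_0])$. Thus $\psi\in\mathcal K$ and $Y_\varepsilon\to Y(M_0,[g_0])$.

Stampacchia's maximum principle, whose constant depends only on \eqref{localsob}, gives
$$\mathop{\rm osc}_{\Omega_t}\psi_\varepsilon\leq\mathop{\rm osc}_{\partial\Omega_t}\psi_\varepsilon+C\|\Delta\psi_\varepsilon\|_\infty\Vol(\Omega_t)^{2/m}.$$
Take $t$ small, and then $\varepsilon$ small. By \eqref{close}, $\sup_{\Omega_t}\psi_\varepsilon\leq(1+2\delta)\inf_{\Omega_t}\psi_\varepsilon$.

Finally, let $g=\psi_\varepsilon^{4/(m-2)}g_\varepsilon$. This is a unit volume Yamabe metric with $\s_g=Y_\varepsilon>(1-\delta)\Y_m$. By \eqref{restricted},
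$$Y_{\re^n}(M\times\re^n,g+\gE)\geq(1-\delta)\Y_{m,n}.$$
On any fixed compact subset of $\Sigma$, a constant multiple of $g$ is $(1+O(\delta))$-bi-Lipschitz to $\hat g$ and has scalar curvature $O(\varepsilon^6)$. Scaling $g$ does not change $Y(M\times\re^n,[g+\gE])$. So we can transplant a compactly supported test function given by Lemma \ref{ends}, and for small $\varepsilon$ we obtain
$$Y(M\times\re^n,[g+\gE])\leq(1+O(\delta))\,\vartheta\,\Y_{m,n}.$$
The constant in $O(\delta)$ depends only on $m$ and $n$. Since $\delta$ is arbitrary, $\vartheta$ cannot be increased.
\end{proof}

\end{document}
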